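\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\y}{\langle y\rangle}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Realizing shrinkers as singularities of closed mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a nonflat properly embedded shrinker in $\RR^3$ is a tangent flow of a closed embedded mean curvature flow at its first singular time if and only if it has finite genus. In every dimension, we realize at an isolated first-time singularity each nonflat shrinker whose ends are conical or cylindrical, and each product of a nonflat closed or asymptotically conical shrinker with $\RR^k$. The proofs rest on a construction that needs no structure at infinity: every shrinker of bounded curvature is the tangent flow of a Brakke flow starting from a smooth closed hypersurface, and any decaying eigenmode can be prescribed as the first-order term.
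\end{abstract}
\maketitle

\section{Introduction}

A closed hypersurface moving by mean curvature becomes singular in finite time, and by Huisken's monotonicity formula its blow-ups at a singular point shrink self-similarly. This paper concerns the converse question of which self-similar solutions occur in this way.

By a \emph{shrinker} we mean a smooth, connected, properly embedded hypersurface $\Sigma^n\subset\RR^{n+1}$ with $\vec H+\frac12x^\perp=0$. An end $E$ of $\Sigma$ is \emph{conical} if, as $\sigma\downarrow0$, $\sigma E$ converges smoothly away from the origin, with multiplicity one, to a cone with smooth embedded link. It is \emph{cylindrical} if, up to a rotation, it is a normal graph over $S^{n-1}(\sqrt{2(n-1)})\times[\zeta_0,\infty)$ of a function that tends to zero with all its derivatives. We call $\Sigma$ asymptotically conical if it has finitely many ends and all are conical.

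Lee--Zhao \cite{LZ}, following work of Stolarski \cite{St} on Ricci flow, realized asymptotically conical shrinkers at the first singular time of closed flows. Chen--Lee--Sun--Zhao \cite{CLSZ} did so for closed shrinkers, asymptotically conical shrinkers, and their products with $\RR^k$. We treat the following classes, which contain theirs:
\begin{equation}\label{e:list}\tag{$\ddagger$}
\begin{minipage}{0.85\textwidth}
\begin{enumerate}
\item shrinkers with finitely many ends (possibly none), each conical or cylindrical;
\item products $\Sigma_0\times\RR^k$, where $\Sigma_0$ is closed or asymptotically conical.
\end{enumerate}
\end{minipage}
\end{equation}

\begin{thm}\label{t:main}
Let $\Sigma$ be a nonflat shrinker in \eqref{e:list}. Then there is a smooth mean curvature flow $M_t$, $t_0\le t<0$, of closed embedded hypersurfaces in $\RR^{n+1}$ such that $M_t/\sqrt{-t}\to\Sigma$ locally smoothly, with multiplicity one, as $t\uparrow0$. The origin is the only singular point at time $0$: the curvature stays bounded outside each neighborhood of it.
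\end{thm}

Two things are new here. Cylindrical ends are allowed, in any number and together with conical ones. Also, products are realized at a single point, whereas the flows of \cite{CLSZ} are singular along a $k$-sphere. Isolated singularities modeled on round cylinders were known; see \cite{AV,SWX}. For surfaces, Theorem \ref{t:main} answers the question completely.

\begin{cor}[Singularity models in $\RR^3$]\label{c:R3}
The tangent flows at singular points of closed embedded mean curvature flows in $\RR^3$, at the first singular time, are exactly the multiplicity-one flows $(\sqrt{-t}\,\Sigma)_{t<0}$ with $\Sigma$ a nonflat shrinker of finite genus.
\end{cor}

Indeed, every such tangent flow has this form by Ilmanen \cite{I95} and Bamler--Kleiner \cite{BK}. Conversely, a shrinker of finite genus in $\RR^3$ belongs to class (1), by L.~Wang \cite[Theorem 1.1]{W} and Sun--Z.~Wang \cite[Appendix A]{SW}. To deduce the corollary from \cite{CLSZ}, one would need Ilmanen's conjecture that only the round cylinder has a cylindrical end (see \cite{W}). To our knowledge that conjecture is open, and we neither use nor prove it. In particular, the corollary covers examples whose ends have not been determined, such as the low-genus shrinkers of \cite{BNS}.

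If the flow may pass through earlier singularities, no description of the ends is needed.

\begin{thm}[Bounded curvature]\label{t:weak}
Let $\Sigma\subset\RR^{n+1}$ be any shrinker with $\sup|A|<\infty$. Then there is a unit-regular integral Brakke flow, starting from a smooth closed embedded hypersurface, whose rescaled flow at $(0,0)$ converges to $\Sigma$ locally smoothly with multiplicity one.
\end{thm}

We can also prescribe how the convergence takes place. Let $L=\Delta-\frac12y\cdot\na+|A|^2+\frac12$ act on $L^2_W=L^2(\Sigma,e^{-|y|^2/4})$.

\begin{thm}[First-order asymptotics]\label{t:first}
Let $\Sigma$ be as in Theorem \ref{t:weak}, and let $\varphi\in L^2_W$ satisfy $L\varphi=-\lambda\varphi$ with $\lambda>0$. The flow can be chosen so that, for some $\beta>\lambda$ and $\theta,k>0$, the rescaled flow in $\{|y|\le e^{\theta\tau}\}$ is the normal graph over $\Sigma$ of a function $u$ with
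\[
|\na^j(u-e^{-\lambda\tau}\varphi)|\le C_je^{-\beta\tau}(1+|y|)^k,\qquad j\ge0.
\]
If $\Sigma$ is nonflat and closed or asymptotically conical, the flow can be chosen to satisfy the conclusions of Theorem \ref{t:main} as well.
\end{thm}

For closed and asymptotically conical shrinkers, first-order asymptotics were prescribed in \cite{CLSZ} in the range $0<\lambda<\frac12$. In the other direction, Song \cite{So} shows that, under a smallness and an integrability hypothesis, a nonzero global graph over an asymptotically conical shrinker has an eigenmode as its leading term.

For $n\ge3$ we do not know whether time $0$ in Theorem \ref{t:weak} can always be made the first singular time, or whether the curvature bound can be dropped. We also do not treat the forced and Riemannian flows of \cite{CLSZ}.

\subsection{Proof ideas}
As in \cite{AV,St,LZ,CLSZ}, we adjust finitely many modes of the initial data so that the flow stays in a box. Our box only involves a fixed ball of the rescaled flow. Outside that ball, a polynomial barrier controls a truncated distance function, in the spirit of \cite{AS,SWX}. This works for weak flows and for every way of closing off $\Sigma$. Since weak flows need not depend continuously on their initial data, we apply degree theory to Allen--Cahn approximations. Degree theory also replaces the Wa\.zewski argument in \cite{C}, and the Allen--Cahn equation is used to select weak flows in \cite{DH}.

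The difficulty with a cylindrical end is that it may pinch before time $0$. An eigenfunction shifts the pinching time at distance $z$ along the end by about $\alpha z^{2+2\lambda}$. Sharp heat kernel bounds show that one can arrange $\alpha\ne0$ on all ends at once, using eigenvalues so close together that nonlinear terms are negligible. We cannot choose the signs, but both signs can be used. If $\alpha>0$, we flare the end and trap it between barriers. If $\alpha<0$, we close it with a cap that retracts smoothly to the origin, as in the degenerate neckpinches of \cite{AV}. For products, we make the flow a graph in the radial direction of $\RR^k$; compare \cite{SS}.

Section \ref{s:pre} collects preliminaries. Sections \ref{s:bar} and \ref{s:box} contain the general construction, and Section \ref{s:first} proves Theorems \ref{t:weak} and \ref{t:first}. Section \ref{s:eig} studies eigenfunctions on cylindrical ends. Sections \ref{s:ends} and \ref{s:prod} prove Theorem \ref{t:main} for classes (1) and (2).

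\section{Preliminary}\label{s:pre}

\subsection{Shrinkers and linearization}
Throughout, $\Sigma=\partial\Omega$ is a shrinker of bounded curvature, $\nu$ is the outward normal, and $\vec H=-H\nu$. We use the variables
\[
\tau=-\log(-t),\quad y=\frac{x}{\sqrt{-t}},\quad \y=(1+|y|^2)^{1/2},\quad r=(|x|^2-t)^{1/2}=e^{-\tau/2}\y .
\]
The rescaled flow has normal speed $S=\frac12y\cdot\nu-H$. Fix a smooth cutoff $\vartheta\colon[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

By \cite{EH}, applied to $\sqrt{-t}\,\Sigma$, all derivatives of $A$ are bounded. Hence so are $y\cdot\nu=2H$ and $A(y^T)=2\na H$. The normal graph of a $C^1$-small function $u$, with normal $\nu_u$, therefore satisfies
\begin{equation}\label{e:graph}
S=(\nu_u\cdot\nu)\,\big(Lu+Q(u)\big).
\end{equation}
Here $Q$ is a smooth function of $(y,u,\na u,\na^2u)$, with bounds uniform in $y$, which is affine in $\na^2u$ and has no constant or linear terms. The rescaled flow equation is $u_\tau=Lu+Q(u)$. Interior estimates always refer to parabolic estimates along $\sqrt{-t}\,\Sigma$. There the drift $\frac12y\cdot\na$ disappears, so the constants are uniform in $y$. Set
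\[
K=4+2\sup_\Sigma|A|^2 .
\]

\begin{lem}\label{l:basic}
(a) $\Sigma$ has a tubular neighborhood of uniform width.

(b) $L$ has discrete spectrum on $L^2_W$. If $L\varphi=-\lambda\varphi$, then $|\na^j\varphi|\le C_j\y^{2\lambda+K}$.
\end{lem}

\begin{proof}
(a) For small $s_0>0$, let $w(y)$ be the smaller of $s_0$ and $\inf\{s>0:y+s\nu\in\Sigma\}$. This function is positive and lower semicontinuous. Suppose $w(y)<s_0$. Disjoint nearby sheets of bounded curvature are almost parallel, so the sheet through $y+w\nu$ is locally the graph of a $C^1$-small function $\hat w\ge w$. By \eqref{e:graph}, $\mathcal A\hat w=0$ for an operator
\[
\mathcal A=a^{ij}\na_i\na_j-\tfrac12y\cdot\na+b\cdot\na+c,\qquad \tfrac12\le (a^{ij})\le2,\quad |b|\le1,\quad c\ge\tfrac14 .
\]
For large $R$, the function $\xi=R^2-|y|^2$ satisfies $\mathcal A\xi\ge|y|^2-2|y|-C+\xi/4>0$ in $B_R$. So the minimum of $w/\xi$ on $\Sigma\cap B_R$ is attained where $w=s_0$, and $w\ge s_0\xi/R^2$. Letting $R\to\infty$ gives $w\equiv s_0$. The same holds for $-\nu$. With the curvature bound, this proves (a).

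(b) This is standard; compare \cite{BW}. Let $\cL=\Delta-\frac12y\cdot\na$. The identity $\cL|y|^2=2n-|y|^2$ gives $\int|y|^2u^2\le16\int|\na u|^2+4n\int u^2$ for the Gaussian measure. Hence $H^1_W\subset L^2_W$ is compact, and the quadratic form of $-(L+\lambda)$ is positive outside a large ball. There $|y|^{2\lambda+K}$ is a supersolution. Testing with $(\pm\varphi-C|y|^{2\lambda+K})_+$ gives the bound for $j=0$, and interior estimates give the rest.
\end{proof}

\subsection{Weak flows}\label{s:weak}
Let $M_p$ be a compact smooth family of closed embedded hypersurfaces. Let $s_p$ be the signed distance to $M_p$, positive on a chosen side, and let $s^\ep_p$ be its radial mollification at scale $\ep$. Solve
\[
\partial_t\phi=\Delta\phi+2\ep^{-2}\phi(1-\phi^2),\qquad \phi(\cdot,t_0)=\tanh(s^\ep_p/\ep),
\]
and set $\chi^\ep_p=(1+\phi)/2$. This depends continuously on $(p,t)$.

We use the following results of \cite{I93,T,TT}. If $\ep_i\to0$ and $p_i\to p$, then along a subsequence the normalized energy measures converge to an integral Brakke flow $\mu_t$ starting from $M_p$. The functions $\chi^{\ep_i}_{p_i}$ converge in $C_{\rm loc}([t_0,\infty);L^1_{\rm loc})$ to characteristic functions $\chi_t$ with $|D\chi_t|\le\mu_t$. For almost every $t$, the multiplicity is odd almost everywhere on the reduced boundary of $\{\chi_t=1\}$ and even almost everywhere else. We call such a pair $(\mu_t,\chi_t)$ a \emph{weak flow} from $M_p$.

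The phase $\chi$ is locally constant off the support of the flow. Weak flows are unit-regular, that is, smooth near points of Gaussian density one. Indeed, at such a point the blow-ups subconverge smoothly to a plane at negative times, by Brakke's theorem \cite{B}. By parity, the phases converge to a half-space. Comparison with spheres shows that this persists for all later times. As $|D\chi_t|\le\mu_t$, the tangent flow is static, and Brakke's theorem applies. In the same way, a weak flow agrees with the classical flow up to the first singular time.

We use pseudolocality \cite[Theorem 1.5 and Remarks 1.6]{INS} in the following form. No global area bound is needed, by the localized monotonicity formula \cite{E}.
\begin{itemize}
\item[(P)] For each $\ep>0$ there is $\delta>0$ with this property. Suppose that at time $t_1$ a weak flow is, in $B_\rho(x)$, a single multiplicity-one graph through $x$ of slope at most $\delta$. Then for $t_1\le t\le t_1+\delta^2\rho^2$ it is, in $B_{\delta\rho}(x)$, a single smooth graph over the same plane, of slope at most $\ep$.
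\end{itemize}

We also need a version of the Ecker--Huisken interior estimates.

\begin{lem}\label{l:EH}
Let $M_t$, $t<T$, be a smooth closed flow. Suppose that near $(x_1,T)$ there are a function $g$ and a continuous ambient vector field $X(x)$ with $(\partial_t-\Delta)g\ge0$ and $0<g\le\nu\cdot X$. Then $|A|$ is bounded near $(x_1,T)$.
\end{lem}

\begin{proof}
Compare $g$ with a small multiple of the caloric function $\rho^2-|x-x_1|^2-2n(t-t_1)$, where $\rho$ is small and $t_1$ is close to $T$. This gives $g\ge c>0$ near $(x_1,T)$. So $\nu\cdot X(x_1)\ge c/2$ in a smaller neighborhood, and \cite[Theorem 3.1]{EH} applies.
\end{proof}

\section{Barrier functions}\label{s:bar}

Fix $\Lambda>0$ and a finite, possibly empty, sum of decaying modes
\[
v=\sum_{\lambda\ge\Lambda}e^{-\lambda\tau}\varphi_\lambda,\qquad L\varphi_\lambda=-\lambda\varphi_\lambda .
\]
Fix $\beta\in(\frac74\Lambda,2\Lambda)$ that is not an eigenvalue of $-L$. Constants may depend on these choices unless we say otherwise, and $\tau$ is always large. By Lemma \ref{l:basic}, $|\na^jv|\le C_jr^{2\Lambda}\y^K$ where $r\le1$. Put
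\[
\ell_0(\tau)=\exp\frac{\Lambda\tau}{2(\Lambda+K)},\qquad U=\vartheta\big(|y|/2\ell_0\big)\,v .
\]
Note that $r^\Lambda\y^K=1$ when $\y=\ell_0$. Thus $U\to0$ in every $C^j(\Sigma)$, and its graph $\Gamma_\tau$ has a uniform tubular neighborhood. The error $\mathcal E=U_\tau-LU-Q(U)$ is supported where $r\le 1$, and
\begin{equation}\label{e:err}
|\na^j\mathcal E|\le C_jr^{4\Lambda}\y^{3K}.
\end{equation}
Here we used that the commutator of $\partial_\tau-L$ with the cutoff has bounded coefficients and is supported where $r^\Lambda\y^K\ge1$.

Let $s$ be the signed distance to $\Gamma_\tau$. Let $f$ be a fixed smooth odd nondecreasing function of $s$, equal to $s$ for $|s|\le s_1$ and constant for $s\ge2s_1$, where $s_1=s_1(\Sigma)$ is small. For a hyperplane $\Pi$ write
\[
\Box=\partial_\tau+\tfrac12y\cdot D-\tr_\Pi D^2 .
\]
In the tubular neighborhood, with $\pi$ the nearest-point projection to $\Gamma_\tau$, we have $\Delta s=H\circ\pi+O(s)$, $y\cdot Ds=(y\cdot\nu)\circ\pi+s$, and $D^2s(Ds,\cdot)=0$. Hence
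\[
|\Box s|\le|\mathcal E|+C_\Sigma|s|+C_\Sigma|\na^\Pi s|^2 ,
\]
with $\mathcal E$ evaluated at the point of $\Sigma$ below $\pi(y)$. Where $|s|\le s_1$ we use $\Box s^2=2s\Box s-2|\na^\Pi s|^2$. Elsewhere $f^2\ge s_1^2$. We obtain, for every $\Pi$,
\begin{equation}\label{e:f}
\Box f^2\le C_0f^2+Cr^{4\beta}\y^{6K}\quad\text{on }\RR^{n+1},\qquad C_0=C_0(\Sigma).
\end{equation}

Define
\[
K'=1+\max\{4K,C_0+2\},\qquad \ell(\tau)=\exp\frac{\Lambda\tau}{2(\Lambda+K')},\qquad \omega=r^{2\beta}\y^{K'-1}.
\]
It will be important that \emph{$K'$ depends only on $\Sigma$}. We have $\ell=o(\ell_0)$, and the choice of $\beta$ gives
\begin{equation}\label{e:weights}
\begin{gathered}
\omega\ge1\ \text{ if }|y|\ge\ell_0,\qquad r^{2\beta}\y^K\le Cr^{5\Lambda/2}\ \text{ if }|y|\le\ell_0,\\
\y\,\omega\le Cr^{5\Lambda/2}\ \text{ if }|y|\le20\ell .
\end{gathered}
\end{equation}

\begin{prop}\label{p:bar}
There is $R_0$ such that for every $C_1$ there is $C_2$ with the following property. Suppose that $|f|\le C_1\omega$ on the support of a rescaled weak flow, both at time $\tau_0$ and in $B_{R_0}\times[\tau_0,\tau_1]$. Then $|f|\le C_2\omega$ on the whole support for $\tau_0\le\tau\le\tau_1$.
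\end{prop}

\begin{proof}
We have $\Box\omega^2=(K'-1+O(\y^{-2}))\omega^2\ge(C_0+1)\omega^2$ outside some $B_{R_0}$. Take $C_2>C_1$ large and let $\Phi=f^2-C_2^2\omega^2$. By \eqref{e:f}, $\Box\Phi\le C_0\Phi$ at all points of the support where $\Phi>0$. Brakke's inequality for the rescaled measures $\tilde\mu_\tau$, with $\Pi$ the tangent plane, gives
\[
\frac d{d\tau}\int\Phi_+^3\,d\tilde\mu_\tau\le\int\Big(\Box\Phi_+^3+\frac n2\Phi_+^3\Big)d\tilde\mu_\tau\le\Big(3C_0+\frac n2\Big)\int\Phi_+^3\,d\tilde\mu_\tau .
\]
The integral vanishes at $\tau_0$, and so it vanishes on $[\tau_0,\tau_1]$.
\end{proof}

\section{Box argument}\label{s:box}

Let $V$ be the span of the eigenfunctions of $-L$ with eigenvalue less than $\beta$. Fix $R\ge R_0+3$ such that $\partial B_R$ is transverse to $\Sigma$ and $\|p\|=\int_{\Sigma\cap B_R}|p|$ is a norm on $V$. Let $\cB=\{p\in V:\|p\|\le2\}$.

Let $\tilde M$ be \emph{any} closed embedded hypersurface that agrees with $\Gamma_{\tau_0}$ in $B_{\ell_0(\tau_0)}$. For $p\in\cB$, let $\tilde M_p$ be obtained by adding
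\begin{equation}\label{e:pert}
u_p=e^{-\beta\tau_0}\,\vartheta\big(4|y|/\ell_0(\tau_0)\big)\,p
\end{equation}
to the graph function. By Lemma \ref{l:basic} and \eqref{e:weights},
\begin{equation}\label{e:up}
|\na^ju_p|+|Lu_p|\le C_jr^{2\beta}\y^K\le C_jr^{5\Lambda/2}\quad\text{on the support of }u_p .
\end{equation}
Put $t_0=-e^{-\tau_0}$, $M=\sqrt{-t_0}\,\tilde M$ and $M_p=\sqrt{-t_0}\,\tilde M_p$. We choose the side of $M_p$ that corresponds to $\Omega$.

\begin{thm}\label{t:box}
If $\tau_0$ is large, there are $p\in\cB$ and a weak flow from $M_p$ with the following property. For all $\tau\ge\tau_0$, the rescaled flow in $B_{8\ell(\tau)}$ is the multiplicity-one normal graph of a function $u$ with
\begin{equation}\label{e:main}
|\na^j(u-v)|\le C_j\,\omega,\qquad j\ge0 .
\end{equation}
The constants do not depend on $\tau_0$ or $\tilde M$. If $\Omega$, $v$ and $\tilde M$ are invariant under a subgroup of $O(n+1)$, then $p$ can be taken invariant.
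\end{thm}

Choose $Y\in C_c(B_R;V)$ such that $p\mapsto\int_\Sigma pY$ is an automorphism of $V$. Let $\tilde\chi_\tau$ be the rescaled phase, and let $\chi_{\Gamma_\tau}$ be the characteristic function of the region below $\Gamma_\tau$. Define
\[
N(\tau)=e^{\beta\tau}\int_{B_R}|\tilde\chi_\tau-\chi_{\Gamma_\tau}|\,dy,\qquad P(\tau)=e^{\beta\tau}\int(\tilde\chi_\tau-\chi_{\Gamma_\tau})\,Y\,dy .
\]
The box is the condition $N\le1$.

\begin{lem}[Interior estimate]\label{l:int}
Let $\tau_0$ be large and $p\in\cB$. If a weak flow from $M_p$ has $N\le1$ on $[\tau_0,\tau_1]$, then it is a graph satisfying \eqref{e:main} in $B_{8\ell(\tau)}$ on that interval.
\end{lem}

\begin{proof}
By (P), Lemma \ref{l:basic}(a) and comparison with spheres, there are $\ep_1,\delta>0$ with the following property. Suppose that
\begin{itemize}
\item[$(*)_\sigma$] at time $\sigma$, the flow in $B_{10\ell(\sigma)}$ is a graph over $\Sigma$ of $C^1$ norm at most $\ep_1$.
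\end{itemize}
Then for $\sigma\le\tau\le\sigma+\delta$ it is a smooth graph $u$, of small $C^1$ norm, in the ball of radius $e^{(\tau-\sigma)/2}(10\ell(\sigma)-1)$. The phase stays below the graph. Since $\ell$ grows at an exponential rate less than $\frac12$, this radius exceeds $10\ell(\tau)-2$, and at $\tau=\sigma+\delta$ it exceeds $10\ell(\tau)+2$.

Statement $(*)_{\tau_0}$ holds. Assume that $(*)$ holds at $\tau_0,\tau_0+\delta,\dots,\sigma$, and let $\tau_2=\min\{\sigma+\delta,\tau_1\}$. Up to time $\tau_2$ the derivatives of $u$ are uniformly bounded, except near the edge of its domain. So $u-U$ solves a linear uniformly parabolic equation with source $-\mathcal E$. The bound $N\le1$, \eqref{e:err}, \eqref{e:up} and the local $L^1$--$L^\infty$ estimate give $|u-U|\le Ce^{-\beta\tau}$ on $\Sigma\cap B_{R_0+1}$. At time $\tau_0$ we have $|f|\le C\omega$ on all of $\tilde M_p$, by \eqref{e:up} and \eqref{e:weights}.

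Proposition \ref{p:bar} now gives $|u-U|\le C\omega$ on the whole graphical region up to time $\tau_2$, with $C$ independent of $\sigma$. By \eqref{e:weights}, $\sup|u|\to0$ as $\tau_0\to\infty$. If $\sigma+\delta\le\tau_1$, interpolation yields $(*)_{\sigma+\delta}$, which closes the induction. Interior estimates and \eqref{e:err} then give \eqref{e:main}.
\end{proof}

\begin{lem}\label{l:exit}
If $\tau_0$ is large, there are no $p\in\cB$, $\tau_1\ge\tau_0$ and weak flow from $M_p$ with $\max_{[\tau_0,\tau_1]}N=1$ and $P(\tau_1)=0$.
\end{lem}

\begin{proof}
Suppose there are examples with $\tau_0\to\infty$. Translate time so that the maximum of $N$ occurs at $0$. Along a subsequence, the time intervals converge to a closed interval $I\ni0$. By Lemma \ref{l:int}, the functions $e^{\beta\tau}(u-v)$, so translated, converge locally smoothly to a function $w$ on $\Sigma\times I$. It is bounded by a fixed polynomial in $y$, and $\int_{\Sigma\cap B_R}|w(0)|=1$. Since $\beta<2\Lambda$, \eqref{e:err} gives $w_\tau=(L+\beta)w$. So the component of $w$ in the $\lambda$-eigenspace is bounded and proportional to $e^{(\beta-\lambda)\tau}$.

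The components with $\lambda>\beta$ vanish, because either $I$ is unbounded below or $w\in V$ at its left endpoint. Thus $w(\tau)\in V$ for all $\tau$. If $I$ is unbounded above, boundedness forces $w=0$. Otherwise $\int_\Sigma wY=0$ at the right endpoint, and again $w=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:box}]
As $\tau_0\to\infty$, we have $N(\tau_0)\to\|p\|$ and $P(\tau_0)\to\int_\Sigma pY$, uniformly on $\cB$. Fix a large $\tau_0$ and any $\bar\tau>\tau_0$. Define $N^\ep(p,\tau)$ and $P^\ep(p,\tau)$ using $\chi^\ep_p$ in place of $\chi$. These functions are continuous. Let
\[
O=\Big\{(p,\tau_1)\in\cB\times[\tau_0,\bar\tau]:\ \max_{[\tau_0,\tau_1]}N^\ep(p,\cdot)<1\Big\},
\]
with slices $O_{\tau_1}$. For small $\ep$ the closure of $O$ misses $\partial\cB\times[\tau_0,\bar\tau]$. Also, $P^\ep$ has no zero on the relative boundary of $O$ for small $\ep$. Otherwise the compactness in Section \ref{s:weak} would produce a weak flow contradicting Lemma \ref{l:exit}.

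Hence $\deg(P^\ep(\cdot,\tau_1),O_{\tau_1},0)$ does not depend on $\tau_1$. At $\tau_1=\tau_0$ it is $\pm1$, since $O_{\tau_0}\supset\{\|p\|\le\frac12\}$ and $P^\ep(\cdot,\tau_0)$ is uniformly close to a fixed automorphism. So $O_{\bar\tau}\ne\emptyset$. Choose $\bar\tau_i\to\infty$, $\ep_i\to0$ and $p_i$ in the corresponding slices, and pass to a limit. We obtain a weak flow with $N\le1$ for all $\tau\ge\tau_0$, and Lemma \ref{l:int} applies.

In the invariant case, use only invariant eigenfunctions to define $V$. The Allen--Cahn solutions are then invariant, and so is the limit $w$ in Lemma \ref{l:exit}.
\end{proof}

\section{Prescribing the first-order asymptotics}\label{s:first}

To \emph{cap off} a hypersurface along a transverse sphere, we intersect one of its sides with the ball, take the boundary, and round the corner. A closed hypersurface inside the ball is left unchanged. If a sequence of hypersurfaces converges smoothly near a sphere transverse to the limit, the caps can be chosen to converge smoothly too.

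We now describe the part of the flow that pseudolocality controls. Let $\Sigma$ be in \eqref{e:list}. Then $\sqrt{-t}\,\Sigma$ converges smoothly, as $t\uparrow0$, to a possibly empty cone $\cC$ outside a closed cone $Z$. In class (2), $Z=\{0\}\times\RR^k$. In class (1), $Z$ consists of the origin and the rays of the cylindrical ends.

In class (1), the cones and rays of distinct ends meet only at the origin. For two cones this follows from the strong maximum principle at $t=0$, and for two rays from Lemma \ref{l:basic}(a). A conical end lies within $O(|y|^{-1})$ of its cone, so it would cross a cylindrical end whose ray lay on that cone.

From now on $\tau_0\to\infty$ along a sequence, and $o(1)$ refers to this limit. Put $\gamma=\Lambda/K'$ and
\[
r_*(t)=\sqrt{-t}\,\ell(\tau)=(-t)^{1/(2+2\gamma)},\qquad t(x)=\max\{t_0,-|x|^{2+2\gamma}\}.
\]
Theorem \ref{t:box} controls the region $|x|<8r_*(t)$. The condition $|x|\ge r_*(t)$ is equivalent to $t\ge t(x)$, and $t(x)=o(|x|^2)$ uniformly in $x\neq0$. Call the initial hypersurfaces $M$ \emph{tame} if:
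\begin{itemize}
\item they lie in a fixed ball and converge smoothly in $\RR^{n+1}\setminus\{0\}$, with multiplicity one, to an embedded hypersurface $M^\infty$ (possibly empty);
\item whenever $r_*(t_0)\le\rho\to0$, we have $\rho^{-1}M\to\cC$ in $C^3_{\rm loc}(\RR^{n+1}\setminus Z)$.
\end{itemize}

\begin{lem}\label{l:outer}
Suppose the initial hypersurfaces are tame, and let $c>0$. There are $c',C>0$ such that the following holds for the flows of Theorem \ref{t:box}. If $|x|\ge c$ or $\dist(x,Z)\ge c|x|>0$, then in $B_{c'|x|}(x)\times[t(x),0]$ the flow is smooth with $|A|\le C/|x|$. After scaling by $1/|x|$, it stays $o(1)$-close in $C^1$ to its slice at time $t(x)$. That slice is close to $\cC$ if $x\to0$.
\end{lem}

\begin{proof}
For $|y|\le4\ell_0$ we have $r^{2\Lambda}\y^K\le C\y^{-K}\le C\y^{-4}$. So at large $|y|$, the functions $U$, $u_p$ and $u-v$ are negligible in $C^3$ at scale $|y|$. Therefore the slices at time $t(x)$, scaled by $1/|x|$, subconverge in $C^3$ near $x/|x|$ to $\cC$ or to a dilate of $M^\infty$. This follows from tameness if $t(x)=t_0$, and from \eqref{e:main} otherwise. After scaling, the remaining time is $o(1)$. Apply (P), interior estimates and comparison with spheres.
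\end{proof}

\begin{proof}[Proof of Theorems \ref{t:weak} and \ref{t:first}]
Take $v=0$ and $\Lambda=1$ for the first theorem, and $v=e^{-\lambda\tau}\varphi$ and $\Lambda=\lambda$ for the second. Cap off $\sqrt{-t_0}\,\Gamma_{\tau_0}$ along the unit sphere, which is transverse to it because $y\cdot\nu$ is bounded. Then apply Theorem \ref{t:box}.

If $\Sigma$ is closed or asymptotically conical, then $Z=\{0\}$ and these initial hypersurfaces are tame. Theorem \ref{t:box} and Lemma \ref{l:outer} then cover every $(x,t)\ne(0,0)$ with $t\le0$.
\end{proof}

\section{Eigenfunctions on cylindrical ends}\label{s:eig}

Let $E$ be a cylindrical end with axis direction $e$. Write $\zeta=y\cdot e$ and $z=x\cdot e$. From now on $y^\perp$ and $x^\perp$ denote the components orthogonal to $e$. Changing the signs of $\nu$ and of all graph functions if necessary, we assume that $\nu$ points away from the axis. After shortening $E$, we have $H\ge c>0$ on $E$. The identities $y\cdot\nu=2H$ and $LH=H$ show that $y\cdot\nu$ and $y\cdot\na H$ are bounded. Hence
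\begin{equation}\label{e:axial}
\nu\cdot e=O(\zeta^{-1}),\qquad \na\log H\cdot\na\zeta=O(\zeta^{-1}).
\end{equation}

\begin{lem}\label{l:asym}
Let $L\varphi=-\lambda\varphi$ and $m=2+2\lambda$. There is a number $\alpha(\varphi)$ such that on $E$
\[
\big|\na^j\big(\varphi/H-\alpha(\varphi)\zeta^m\big)\big|\le C_j\zeta^{m-1/2},\qquad j\ge0 .
\]
\end{lem}

\begin{proof}
Let $\cL_H=\cL+2\na\log H\cdot\na$. Then $g=\varphi/H$ solves $(\cL_H+\frac m2)g=0$. By \eqref{e:axial} and $\cL\zeta=-\zeta/2$, we have $\cL_H\zeta^k=-\frac k2\zeta^k+O(\zeta^{k-2})$. So for a large fixed $k$ and all $\ep>0$, the function $\zeta^m-\zeta^{m-1}+\ep\zeta^k$ is a positive strict supersolution on a fixed subend, and it grows faster than $g$. The maximum principle, with $\ep\to0$, shows that $h=g/\zeta^m$ is bounded. By interior estimates, so are its derivatives. In cylindrical coordinates $(\theta,\zeta)$,
\begin{equation}\label{e:h}
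\big(\Delta_{\rm cyl}-\tfrac\zeta2\partial_\zeta\big)h=a*\na^2h+b*\na h+O(\zeta^{-1}),
\end{equation}
where $a,b\to0$ as $\zeta\to\infty$. These bounds also hold for all derivatives of $a$, $b$ and the last term.

We claim that $|\na h|\le C\zeta^{-1/2}$. Suppose not. Choose $y_i$ that maximizes $\min\{\zeta,i\}^{1/2}|\na h|$ up to a factor $2$, and let $d_i=|\na h(y_i)|$. Then $\zeta_i^{1/2}d_i\to\infty$ and $|\na h|\le2d_i\max\{1,(\zeta_i/\zeta)^{1/2}\}$. For $\tau\le0$ put
\[
h_i(\theta,\xi,\tau)=d_i^{-1}\big(h(\theta,\zeta_ie^{\tau/2}+\xi)-h(y_i)\big).
\]
The spatial gradients are locally bounded. By \eqref{e:h} and interior estimates, a subsequence converges locally smoothly to a solution of $\partial_\tau h_\infty=\cL h_\infty$ on the full cylinder. It is nonconstant at $\tau=0$, and $|\na h_\infty|\le2e^{-\tau/4}$. But the first nonzero eigenvalue of $-\cL$ on the cylinder is $\frac12$. So the $L^2_W$ distance from $h_\infty(\tau)$ to the constants is at least $ce^{-\tau/2}$ for $\tau\le0$. This contradicts the gradient bound and proves the claim.

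Interior estimates give $|\na^jh|\le C_j\zeta^{-1/2}$ for $j\ge1$, and then \eqref{e:h} gives $\partial_\zeta h=O(\zeta^{-3/2})$. Integrating in $\zeta$ proves the lemma.
\end{proof}

\begin{prop}\label{p:window}
Let $\eta>0$. For every sufficiently large $\Lambda$ there is an eigenfunction $\varphi$ with eigenvalue in $[\Lambda,(1+\eta)\Lambda]$ and $\alpha(\varphi)\ne0$.
\end{prop}

\begin{proof}
Let $\varphi_j$ be an orthonormal eigenbasis of $L^2_W$, with numbers $\lambda_j,m_j,\alpha_j$ as above. Put $F(X)=\sum_j\alpha_j^2X^{m_j}$. We will show that
\begin{equation}\label{e:F}
\log F(X)=X/2+o(X)\qquad\text{as }X\to\infty .
\end{equation}
This suffices. Indeed, suppose that $\alpha_j=0$ whenever $|m_j-m|\le\eta'm$, for a fixed $\eta'>0$. Then for every $\kappa>0$,
\[
F(2m)\le e^{-\kappa(1+\eta')m}F(2me^\kappa)+e^{\kappa(1-\eta')m}F(2me^{-\kappa}).
\]
For small $\kappa$, both $e^\kappa-\kappa(1+\eta')$ and $e^{-\kappa}+\kappa(1-\eta')$ are less than $1$. This contradicts \eqref{e:F} when $m$ is large.

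For $u=\sum u_j\varphi_j\in L^2_W$, define $w(x,t)=e^{-\tau}(e^{\tau L}u/H)(y)$ on $\sqrt{-t}\,E$, $-1\le t<0$. It is a quotient of two solutions of $\partial_t-\Delta-|A|^2$, so
\[
\mathcal Pw:=(\partial_t-\Delta-2\na\log H\cdot\na)w=0 .
\]
By \eqref{e:axial}, on functions $B(z,t)$ we have
\begin{equation}\label{e:P}
\mathcal PB=B_t-aB_{zz}-bB_z,\qquad 0\le1-a\le C/z^2,\quad |b|\le C/z .
\end{equation}
If the sum defining $u$ is finite, Lemma \ref{l:asym} gives, for $s>0$,
\begin{equation}\label{e:trace}
\lim_{t\uparrow0}w|_{z=s}=\sum u_j\alpha_js^{m_j}.
\end{equation}

\emph{Upper bound.} As $|A|$ is bounded, the weighted monotonicity formula \cite{E} and the Cauchy--Schwarz inequality give, for $\tau>0$,
\begin{equation}\label{e:ker}
|e^{\tau L}u(y)|\le C_\tau\int_\Sigma|u(y')|e^{-|y'-x|^2/4}\,dy'\le C_\tau e^{|x|^2/4}\|u\|_{L^2_W}.
\end{equation}
Here we used $-\frac12|y'-x|^2+\frac14|y'|^2=-\frac14|y'-2x|^2+\frac12|x|^2$, and that $\Sigma$ has bounded area in unit balls.

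Let $u$ be a finite sum of modes with $\lambda_j\ge0$, of norm one, and let $0<\ep<1/3$. By \eqref{e:ker}, $|w|\le C_\ep e^{z^2/4}$ at $t=-\ep$. Applying \eqref{e:ker} to $e^{(\tau-1)L}u$ gives $|w|\le C$ on $\sqrt{-t}\,\partial E$ for $t\ge-\ep$. By \eqref{e:P}, the function $B=\exp\frac{z^2+C_1}{4(1-\ep-t)}$ satisfies $\mathcal PB\ge0$ if $C_1$ is large. Since $w$ grows polynomially, $|w|\le C_\ep B$ for $-\ep\le t<0$.

Only finitely many $\lambda_j$ are negative, so \eqref{e:trace} yields $F(s^2)\le C_\ep e^{s^2/(2-2\ep)}$ for $s\ge1$. The bound on $w$ is uniform in $t$, so \eqref{e:trace} extends to all $u\in L^2_W$ by density.

\emph{Lower bound.} For large $s$, on the region $|z-s+st|\le\pi/2$, let
\[
B=\xi\,e^\Theta,\qquad\xi=\cos^2(z-s+st),\qquad\Theta=\tfrac s2(z-2s)+\big(\tfrac{s^2}4-C_1\big)(t+1).
\]
There $z\ge s/2$, and $\xi''=2-4\xi$. So \eqref{e:P} gives
\begin{align*}
e^{-\Theta}\mathcal PB&=(1-a)\big(s\xi'+\tfrac{s^2}4\xi\big)-a\xi''-b\big(\xi'+\tfrac s2\xi\big)-C_1\xi\\
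&\le-2a+(C-C_1)\xi+C/s<0
\end{align*}
for large $C_1$ and $s$. Let $u=HB(\cdot,-1)$, extended by zero. Then $\|u\|_{L^2_W}\le e^{-s^2/2+Cs}$. The semigroup preserves positivity, so $w\ge0$, and the maximum principle gives $w\ge B$. By \eqref{e:trace},
\[
e^{-s^2/4-C_1}=B(s,0)\le F(s^2)^{1/2}\,\|u\|_{L^2_W}.
\]
Thus $F(s^2)\ge e^{s^2/2-Cs}$, which completes the proof of \eqref{e:F}.
\end{proof}

\section{The case of conical and cylindrical ends}\label{s:ends}

We prove Theorem \ref{t:main} for class (1).

\subsection{The arrival time of an end}
On a cylindrical end $E$ we have $y\cdot\nu=2H>0$, so $|y^\perp|/\zeta$ decreases strictly along each meridian. The dilates of $E$ therefore foliate a thin cone $\cW=\{|x^\perp|\le\delta_0z\}$, minus its axis. Take $\delta_0$ so small that these cones meet each other and $\cC$ only at the origin.

Define $\psi$ on $\cW$ by $x\in\sqrt{\psi(x)}\,E$, with $\psi=0$ on the axis. It is homogeneous of degree two, and $|D\psi|=1/H$ on $E$. Let $\psi_0=|x^\perp|^2/(2n-2)$. Translates of the flow $\sqrt{-t}\,E$ along the axis converge to the shrinking cylinder. So $\psi-\psi_0\to0$ smoothly as $z\to\infty$, with $\psi$ in a compact subset of $(0,\infty)$. By homogeneity, $|D\psi|$ and its component orthogonal to $e$ are comparable to $\sqrt\psi$ and to $|x^\perp|$, and $|D^2\psi|\le C$.

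\begin{lem}\label{l:psi}
If the unit vector $\nu$ is parallel to $D\psi-be$, then
\[
|\tr_{\nu^\perp}D^2\psi-1|\le C\big(|b|/z+b^2/\psi\big).
\]
\end{lem}

\begin{proof}
Let $\mathbf n=D\psi/|D\psi|$ and $\ep=b/|D\psi|$. We may assume $|\ep|\le\frac12$. The level sets $\{\psi=-t\}$ move by mean curvature, so $\tr_{\mathbf n^\perp}D^2\psi=1$. The left side is thus $|D^2\psi(\nu,\nu)-D^2\psi(\mathbf n,\mathbf n)|$. Euler's identities $x\cdot D\psi=2\psi$ and $D^2\psi(x,\cdot)=D\psi$ give $|\mathbf n\cdot e|+|D^2\psi(e,\cdot)|\le C\sqrt\psi/z$. Substituting $\nu=\pm(\mathbf n-\ep e)/|\mathbf n-\ep e|$ bounds the difference by $C(|\ep|\sqrt\psi/z+\ep^2)$.
\end{proof}

\subsection{The choice of modes}
Let $\eta=1/(8K')$, which depends only on $\Sigma$. Choose $\Lambda\ge3$ so that Proposition \ref{p:window} applies to every cylindrical end. A vector space is not a finite union of proper subspaces. So there is a sum $v=\sum e^{-\mu\tau}\varphi_\mu$ over eigenvalues $\mu\in[\Lambda,(1+\eta)\Lambda]$ such that on each cylindrical end some $\alpha(\varphi_\mu)$ is nonzero.

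Fix one such end. Let $\lambda$ be the least eigenvalue with $\alpha:=\alpha(\varphi_\lambda)\ne0$, let $m=2+2\lambda$, and put
\[
q=\alpha e^{-\lambda\tau}\zeta^m=\alpha z^{2\lambda}\zeta^2=\alpha z^m/|t| .
\]
Consider the range $\ell/2\le\zeta\le5\ell_0$. There $z$ and $q$ are $o(1)$, and $z^\Lambda\zeta^{K'}\ge c$. By Lemma \ref{l:asym},
\[
e^{-\mu\tau}\varphi_\mu=Hz^{2\mu}\big(\alpha(\varphi_\mu)\zeta^2+O(\zeta^{3/2})\big).
\]
The ratio of each remainder to $|q|$ is at most $Cz^{-2\eta\Lambda}\zeta^{-1/2}\le C\zeta^{-1/4}$. The main terms with $\mu>\lambda$ are $o(q)$. So in this range
\begin{equation}\label{e:vq}
v=qH+o(q)\ \text{ in }C^2,\qquad Lv=-\lambda qH+o(q),\qquad r^{5\Lambda/2}=o(q).
\end{equation}

\subsection{The initial hypersurface}
Let $\tau=\tau_0$, and consider the level set $\Psi:=\psi(y)-q(\zeta)=1$. On it $\frac12y\cdot D\Psi=1-\lambda q$. Where $|q|\le\frac12$, Lemma \ref{l:psi} gives
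\begin{equation}\label{e:level}
|D\Psi|\,H=1+O(q/\zeta^2),\qquad|D\Psi|\,S=-\lambda q+O(q/\zeta^2).
\end{equation}
For $\ell_0\le\zeta\le5\ell_0$, the level set is the graph over $E$ of a function $\hat v=qH+o(q)$ in $C^2$. By \eqref{e:graph} and \eqref{e:level}, $L\hat v=-\lambda qH+o(q)$.

We modify $\Gamma_{\tau_0}$ on each cylindrical end. For $|y|\le4\ell_0$ we take the graph of $\vartheta v+(1-\vartheta)\hat v$, where $\vartheta=\vartheta(|y|/2\ell_0)$. This function satisfies the same estimates \eqref{e:vq} as $v$, because $[L,\vartheta]$ has bounded coefficients. Beyond that we take $\{\psi=1+q\}$.

If $\alpha<0$, we make one more change. In $\Psi$ we replace $\psi$ by $\psi_0+\xi(q)(\psi-\psi_0)$, where $\xi$ is a cutoff equal to $1$ for $q\ge-\frac12$ and to $0$ for $q\le-\frac34$. The tube then closes up smoothly at $q=-1$. Where $q\le-\frac12$ we have $D^2\Psi=D^2\psi_0+o(1)$ and $\frac12y\cdot D\Psi=1-\lambda q+o(1)$. The trace of $D^2\psi_0$ over any hyperplane lies in $[1,2]$. So on this part
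\begin{equation}\label{e:tip}
|D\Psi|\,H\ge1-o(1)>0,\qquad|D\Psi|\,S\ge\tfrac\lambda2-1-o(1)>0 .
\end{equation}

Scale by $\sqrt{-t_0}$. Away from the origin, the result converges smoothly to the union of $\cC$ and the horns $\{\psi=\alpha z^m\}$ with $\alpha>0$. Choose $r_0$ small so that, in $B_{4r_0}$, each horn lies inside its cone $\cW$ and is transverse to $\partial B_{3r_0}$. Cap off along that sphere. The resulting hypersurfaces $M$ are tame. Take the flow given by Theorem \ref{t:box}, and let $T$ be its first singular time. As $\Sigma$ is nonflat, $T\le0$.

\subsection{Regularity}
It suffices to bound the curvature near each $(x_1,T)\ne(0,0)$, for then $T=0$. Let
\[
\cW_t=\cW\cap\{r_*(t)\le z\le r_0\}.
\]
By Theorem \ref{t:box} and Lemma \ref{l:outer}, we need only treat points $x_1$ in the interior of $\cW_T$, for each cylindrical end.

By Lemma \ref{l:outer}, the flow never meets the side $|x^\perp|=\delta_0z$ of $\cW_t$. At the top $z=r_0$, it is empty if $\alpha<0$, and $o(1)$-close to the horn if $\alpha>0$. At the bottom $z=r_*(t)$, \eqref{e:main} and \eqref{e:weights} show that $u-v$ in $C^2$, and $L(u-v)$, are $O(r^{5\Lambda/2})$. So \eqref{e:vq} and \eqref{e:graph} give
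\begin{equation}\label{e:bottom}
\psi(y)=1+q+o(q),\qquad H>0,\qquad S=-\lambda qH+o(q)
\end{equation}
at the bottom, for all $t_0\le t<T$. By \eqref{e:up}, the same holds at time $t_0$ for $\ell\le\zeta\le4\ell_0$.

\medskip
\noindent\emph{Case 1: $\alpha<0$.} We use Smoczyk's function \cite{Sm},
\[
J=x\cdot\nu+2tH=2\sqrt{-t}\,S .
\]
Both $H$ and $J$ solve $(\partial_t-\Delta)g=|A|^2g$. By \eqref{e:level}, \eqref{e:tip} and \eqref{e:bottom}, they are positive on the parabolic boundary of $M_t\cap\cW_t$. Hence they are positive throughout. Since $t<0$, we get $0<J\le x\cdot\nu$, and Lemma \ref{l:EH} applies.

\medskip
\noindent\emph{Case 2: $\alpha>0$.} We first show that
\begin{equation}\label{e:trap}
\psi(x)+t=(1+o(1))\,\alpha z^m\qquad\text{on }M_t\cap\cW_t,\quad t<T .
\end{equation}
This holds on the parabolic boundary. For $0<\ep<\alpha/2$, let
\[
B^\pm=(\alpha\pm\ep)z^m\pm C_1tz^{m-2}.
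\]
In $\cW_t$ we have $t=o(z^2)$, so the second term is negligible in $B^\pm$ and its $z$-derivatives. Thus $B^-<\psi+t<B^+$ on the parabolic boundary.

At a first interior point where $\psi+t=B^\pm$, the normal is parallel to $D\psi-B^\pm_ze$, and $\psi\ge\alpha z^m/4$. By Lemma \ref{l:psi},
\[
(\partial_t-\Delta)(\psi+t-B^\pm)=1-\tr_{\nu^\perp}D^2\psi-B^\pm_t+B^\pm_{zz}|\na z|^2=\big(\mp C_1+O(1)\big)z^{m-2},
\]
where $O(1)$ does not depend on $C_1$. For large $C_1$ this has the wrong sign at a first contact. This proves \eqref{e:trap}.

Fix a large constant $q_0$. By \eqref{e:trap}, on $\cW\cap\{\zeta\ge\ell,\ q\le4q_0\}$ the rescaled flow lies within $o(1)$ of $\{\psi=1+q\}$. These hypersurfaces are locally $o(1)$-close to round cylinders, whose radii are bounded above and below and vary at a bounded rate. The edge $q=2q_0$ is at $\zeta=Ce^{\lambda\tau/m}$, and $\lambda/m<\frac12$.

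We can therefore repeat the induction of Lemma \ref{l:int}, with $\{\psi=1+q\}$ in place of $\Sigma$ and this edge in place of $10\ell$. At each step, (P) extends the graph past the next edge, and \eqref{e:trap} with interpolation restores the $C^1$ bound. Near $\zeta=\ell$ we use Theorem \ref{t:box}. It follows that on $\{q\le\frac32q_0\}$ the flow is a single graph, smoothly $o(1)$-close to $\{\psi=1+q\}$.

Let $z_1=x_1\cdot e$ and $t_1=\max\{t_0,-\alpha z_1^m/q_0\}$. If $T\le t_1$, then $q\le q_0$ at $(x_1,T)$, and we are done. Otherwise, at time $t_1$ the flow near height $z_1$ is a single tube with bounded geometry at the scale
\[
(\alpha z_1^m-t_1)^{1/2}\ge(q_0|t_1|)^{1/2},
\]
with bounds independent of $q_0$. This follows from the construction if $t_1=t_0$, and from the previous paragraph otherwise. If $q_0$ was chosen large enough, (P) keeps this tube smooth until time $0$. This proves Theorem \ref{t:main} for class (1).\qed

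\section{The case of products}\label{s:prod}

Let $\Sigma=\Sigma_0\times\RR^k$ with $\Sigma_0=\partial\Omega_0$, where we take $\Omega_0$ bounded if $\Sigma_0$ is closed. Write $x=(x',x'')$ and $y=(y',y'')$, and now let $z=|x''|$ and $\zeta=|y''|$.

Let $\varphi_0>0$ be the first eigenfunction of $\Sigma_0$, with $L\varphi_0=\frac a2\varphi_0$. Then $1\le a\le K$, and
\begin{equation}\label{e:phi0}
\varphi_0\ge c\langle y'\rangle^{1-a},\qquad|\na^l\varphi_0|\le C_l\langle y'\rangle^{1-a-l}.
\end{equation}
Indeed, on a conical end $|A|^2=O(|y'|^{-2})$. So $|y'|^{1-a}\mp|y'|^{-a}$ are a supersolution and a subsolution of $L-\frac a2$, and we compare as in Lemma \ref{l:asym}. The derivative bounds follow from interior estimates, since $\sqrt{-t}\,\Sigma_0$ is smooth up to $t=0$ away from the origin.

Fix an integer $j>a/2$. Let $h(\zeta)=\zeta^{2j}+\cdots$ be the radial polynomial on $\RR^k$ with $\cL h=-jh$. Choose $R_1\ge1$ so that $h'\ge\zeta^{2j-1}$ for $\zeta\ge R_1$. Take
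\[
\Lambda=j-a/2,\qquad v=-e^{-\Lambda\tau}h(\zeta)\varphi_0(y').
\]

\subsection{The initial hypersurface}
Let $d$ be the signed distance to $\Sigma_0$, positive in $\Omega_0$, and let $\pi$ be the nearest-point projection. Both are smooth on $\{|d|\le2\ep\langle y'\rangle\}$ for some $\ep>0$. Using a cutoff, choose $G(y')$ equal to $d/(\varphi_0\circ\pi)$ where $|d|\le\ep\langle y'\rangle$, and to $\operatorname{sgn}(d)\langle y'\rangle^a$ where $|d|\ge2\ep\langle y'\rangle$. By \eqref{e:phi0}, $|D^lG|\le C_l\langle y'\rangle^{a-l}$. Moreover $|DG|\ge c\langle y'\rangle^{a-1}$ where $|d|\le\ep\langle y'\rangle$, and $|G|\ge c\langle y'\rangle^a$ elsewhere. Consider
\begin{equation}\label{e:G}
\{G(y')=e^{-\Lambda\tau_0}h(\zeta)\}.
\end{equation}
In $B_{\ell_0}$ the right side is $O(r^{2\Lambda}\y^a)=o(1)$, so there \eqref{e:G} is the graph of $v$. It is a smooth hypersurface, because $h'\ne0$ where $\zeta\ge R_1$, and $DG\ne0$ on the rest of it.

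Scaled by $\sigma=\sqrt{-t_0}/\rho$, it becomes
\[
\{\sigma^aG(x'/\sigma)=\rho^{2\Lambda}\sigma^{2j}h(z/\sigma)\}.
\]
As $\sigma\to0$, the left side subconverges, locally uniformly and smoothly off $x'=0$, to a function $G_0$ whose zero set is the cone of $\Sigma_0$ together with the origin. For $\rho=1$, the limit $\{G_0=z^{2j}\}$ is smooth away from the origin and meets $Z$ only there. For $\rho\to0$, the limit off $Z$ is $\cC$.

So, after passing to a subsequence and capping off along a transverse sphere of radius between $1$ and $2$, we obtain tame $O(k)$-invariant initial hypersurfaces. Take the invariant flow of Theorem \ref{t:box}, with first singular time $T\le0$.

\subsection{Regularity}
Let $J=\nu\cdot x''/z$. By symmetry, $\nu\cdot e=J\,(x''\cdot e)/z$ for $e\in\{0\}\times\RR^k$. Hence
\begin{equation}\label{e:J}
(\partial_t-\Delta)J=\big(|A|^2-(k-1)z^{-2}\big)J .
\end{equation}
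On the set where $|x'|\le2z$, $z\ge R_1\sqrt{-t}$ and $|x|\le\frac12$, we have
\begin{equation}\label{e:Jlow}
J\ge cz^{2\Lambda}\qquad\text{if }t=t_0\ \text{ or }\ |x|\le7r_*(t).
\end{equation}
Indeed, $-\partial_\zeta v\ge ce^{-\Lambda\tau}\zeta^{2j-a}=cz^{2\Lambda}$ by \eqref{e:phi0}, while the gradients of $u-v$ and $u_p$ are $O(r^{5\Lambda/2})$. On the rest of the initial hypersurface, \eqref{e:Jlow} follows from \eqref{e:G} and $|DG|\le C\zeta^{a-1}$.

For a small $r_0>0$, let
\[
\cW_t=\{|x'|\le z,\ R_1\sqrt{-t}\le z\le r_0\}.
\]
We claim that $J>0$ on the parabolic boundary of $M_t\cap\cW_t$. At the initial time and where $|x|\le7r_*(t)$, this is \eqref{e:Jlow}. At $z=r_0$ it follows from \eqref{e:Jlow} and Lemma \ref{l:outer}.

There remain the points $x_1\in M_t$ with $|x_1'|=z_1\le r_0$ and $t\ge t_1:=t(x_1)$. By Lemma \ref{l:outer}, $|A|^2\le C/z_1^2$ in $B_\rho(x_1)$ for $t\ge t_1$, where $\rho=c'z_1$ with $c'$ small. Let $e=(0,x_1''/z_1)$. By \eqref{e:Jlow}, $\nu\cdot e\ge c_1z_1^{2\Lambda}$ in that ball at time $t_1$. Fix an integer $l>\Lambda/\gamma$, and let
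\[
b=\rho^{-2}\big(|x-x_1|^2+(2n+4l)(t-t_1)\big).
\]
Then $(\partial_t-\Delta)b^l\ge0$. So the function
\[
\nu\cdot e-c_1z_1^{2\Lambda}+2e^{C(t-t_1)/z_1^2}\,b^l
\]
is a supersolution of $\partial_t-\Delta-|A|^2$ in the ball, and it is nonnegative on the parabolic boundary. Since $|t_1|\le Cz_1^{2+2\gamma}$, we get
\[
J(x_1,t)\ge c_1z_1^{2\Lambda}-Cz_1^{2\gamma l}>0
\]
if $r_0$ is small. This proves the claim.

By \eqref{e:J}, $J>0$ on $M_t\cap\cW_t$ for all $t<T$. At an interior point $x_1$ of $\cW_T$, Lemma \ref{l:EH} applies with $g=\nu\cdot e$ and $e=(0,x_1''/z_1)$. Every other point $(x_1,T)\ne(0,0)$ is covered by Theorem \ref{t:box} or Lemma \ref{l:outer}. Hence $T=0$, and the origin is the only singular point. This completes the proof of Theorem \ref{t:main}.\qed

\begin{thebibliography}{CLSZ}
\bibitem[AS]{AS} L. Ambrosio and H. M. Soner, \emph{Level set approach to mean curvature flow in arbitrary codimension}, J. Differential Geom. 43 (1996).
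\bibitem[AV]{AV} S. Angenent and J. Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997).
\bibitem[BK]{BK} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem[BW]{BW} J. Bernstein and L. Wang, \emph{A topological property of asymptotically conical self-shrinkers of small entropy}, Duke Math. J. 166 (2017).
\bibitem[B]{B} K. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem[BNS]{BNS} R. Buzano, H. T. Nguyen and M. Schulz, \emph{Noncompact self-shrinkers for mean curvature flow with arbitrary genus}, arXiv:2110.06027.
\bibitem[C]{C} J. Chen, \emph{Prescribing finite first singular sets of mean curvature flow in $\RR^3$}, arXiv:2611.29429.
\bibitem[CLSZ]{CLSZ} J. Chen, T.-K. Lee, A. Sun and X. Zhao, \emph{Closed mean curvature flows with prescribed tangent flows}, arXiv:2607.23879.
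\bibitem[DH]{DH} J. M. Daniels-Holgate, \emph{Non-uniqueness in mean curvature flow: non-canonical solutions via the parabolic Allen--Cahn}, arXiv:2510.06979.
\bibitem[E]{E} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.
\bibitem[EH]{EH} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991).
\bibitem[I93]{I93} T. Ilmanen, \emph{Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. 38 (1993).
\bibitem[I95]{I95} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint, 1995.
\bibitem[INS]{INS} T. Ilmanen, A. Neves and F. Schulze, \emph{On short time existence for the planar network flow}, J. Differential Geom. 111 (2019).
\bibitem[LZ]{LZ} T.-K. Lee and X. Zhao, \emph{Closed mean curvature flows with asymptotically conical singularities}, preprint, 2024.
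\bibitem[SS]{SS} M. S\'aez and O. Schn\"urer, \emph{Mean curvature flow without singularities}, J. Differential Geom. 97 (2014).
\bibitem[Sm]{Sm} K. Smoczyk, \emph{Starshaped hypersurfaces and the mean curvature flow}, Manuscripta Math. 95 (1998).
\bibitem[So]{So} Q. Song, \emph{Convergence rate of rescaled mean curvature flows over asymptotically conical shrinkers}, arXiv:2611.31476.
\bibitem[St]{St} M. Stolarski, \emph{Closed Ricci flows with singularities modeled on asymptotically conical shrinkers}, preprint, 2022.
\bibitem[SW]{SW} A. Sun and Zhichao Wang, \emph{Compactness of self-shrinkers in $\RR^3$ with fixed genus}, arXiv:1811.05387.
\bibitem[SWX]{SWX} A. Sun, Zhihan Wang and J. Xue, \emph{Passing through nondegenerate singularities of mean curvature flows}, preprint, 2025.
\bibitem[TT]{TT} K. Takasao and Y. Tonegawa, \emph{Existence and regularity of mean curvature flow with transport term in higher dimensions}, Math. Ann. 364 (2016).
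\bibitem[T]{T} Y. Tonegawa, \emph{Integrality of varifolds in the singular limit of reaction-diffusion equations}, Hiroshima Math. J. 33 (2003).
\bibitem[W]{W} L. Wang, \emph{Asymptotic structure of self-shrinkers}, arXiv:1610.04904.
\end{thebibliography}

\end{document}
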